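\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{A Bose glass at finite coupling: exponential decay of correlations in the disordered Lieb-Liniger gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\bf Abstract.} We study one-dimensional bosons with a repulsive point interaction of finite strength $g$ in an Anderson-type random potential. For any strength of the disorder and any chemical potential we prove that, if $g$ is large enough, the one-particle density matrix of the ground state and of the low-temperature Gibbs states decays exponentially, uniformly in the volume. Its largest eigenvalue grows at most logarithmically, and the superfluid density vanishes. The same holds for every $g>0$ at small positive density. This extends results of Seiringer and Warzel for $g=\infty$. The main tool is a Simon-Lieb inequality for the Bose gas.
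\end{abstract}

\section{Introduction}

Repulsive bosons in a random potential are expected to have an insulating phase at positive density, the Bose glass, in which correlations decay exponentially and the superfluid stiffness is zero \cite{GS,FWGF}. In one dimension any amount of disorder should produce this phase once the repulsion is strong enough. Seiringer and Warzel \cite{SW} confirmed this for infinite repulsion, i.e., for the Tonks-Girardeau gas, which can be mapped to free fermions (see \cite{KP,SiW} for the lattice analogue). Their estimates rest on determinant formulas that are lost at any finite coupling.

Rigorous results with genuine interactions concern other regimes. They include mean-field limits, where condensation survives the disorder \cite{SYZ,KMSY}, the exclusion of condensation into strongly localized states (see \cite{BKPS} and references therein), quasi-periodic fermionic chains \cite{Mas}, and low-lying excitations above the vacuum of the random XXZ chain \cite{BW,EKS}. We are not aware of an earlier proof of exponential decay for the random Bose gas at finite coupling and positive density. Such a proof is the purpose of this paper.

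Its starting point is a correlation inequality which plays the role of the geometric resolvent identity. It bounds the two-point function of the interacting gas by that of a subinterval, decoupled from the rest. Inequalities of this type go back to Simon, Lieb and Rivasseau \cite{Sim,Lieb,Riv} for classical spins. We prove ours by reversing a path in a system of two replicas, as van Engelenburg and Lis \cite{EL} did for the classical XY model, using a loop expansion akin to those for quantum spins \cite{AN,Uel}. The inequality reduces the problem to an estimate in one fixed finite volume, and that estimate is stable when $g=\infty$ is replaced by a large finite value. Correlation inequalities were combined with multiscale analysis in a similar way for the Ising model in a random transverse field \cite{CKP}.\\

We consider the Lieb-Liniger Hamiltonian \cite{LL} on a ring of integer length $L\geq4$,
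\begin{equation}\label{eq:H}
\mathcal H_L=\bigoplus_{N\geq0}\Big[\sum_{j=1}^N\Big(-\frac{d^2}{dx_j^2}+V_\omega(x_j)-\mu\Big)+g\sum_{1\leq j<k\leq N}\delta(x_j-x_k)\Big],
\end{equation}
defined by its quadratic form on the bosonic Fock space. Here $\mu\in\R$ and $g\in(0,\infty]$. The value $g=\infty$ means that wave functions vanish when two particles meet. We write $\langle\cdot\rangle$ for the Gibbs state at inverse temperature $\beta\in(0,\infty]$, where $\beta=\infty$ denotes the zero-temperature limit, i.e., the ground state. Two quantities will be studied.
\begin{enumerate}
\item The {\bf one-particle density matrix} $\gamma$ has the non-negative kernel $\gamma(x,y)=\langle a^*(y)a(x)\rangle$. Bose-Einstein condensation (BEC) means that $\|\gamma\|$ is of order $L$.
\item Let $E_L(N,\theta)$ be the lowest eigenvalue of the $N$-particle part of \eqref{eq:H} with boundary conditions twisted by the phase $e^{i\theta}$, and let $N_\mu$ be the smallest minimizer of $E_L(\cdot,0)$. As in \cite{SW}, the {\bf superfluid density} is
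\begin{equation}\label{eq:rhos}
\rho_s:=\limsup_{\theta\to0}\frac1{\theta^2}\limsup_{L\to\infty}L\big(E_L(N_\mu,\theta)-E_L(N_\mu,0)\big).
\end{equation}
It is non-negative by the diamagnetic inequality.
\end{enumerate}

\section{Results}

\subsection{The random potential and one-particle localization}

Throughout, $V_\omega$ is the continuum Anderson potential
\begin{equation}
V_\omega(x)=V_0(x)+\sum_{j\in\Z}\omega_j1_{I_j}(x),\qquad I_j:=(j-1,j],
\end{equation}
with $V_0$ bounded and $1$-periodic. The $\omega_j$ are independent with a common density. We assume that this density is of bounded variation, vanishes outside an interval $[0,w]$, and is bounded away from zero on it. The uniform distribution is an example, and $w>0$ may be arbitrarily small.

Let $e_0$ be the bottom of the spectrum of $-d^2/dx^2+V_0$ on $\R$. For $\mu>e_0$ the gas has positive density: $\liminf N_\mu/L>0$ almost surely. Indeed, placing single particles in disjoint intervals where the $\omega_j$ are small gives $E_L(N_\mu,0)\leq-cL$ for large $L$, while $E_L(N,0)\geq-CN$.

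We use one result from the theory of random operators. Let $\varphi_j$ and $\lambda_j$ be the normalized Dirichlet eigenfunctions and the eigenvalues of $-d^2/dx^2+V_\omega$ on an interval with integer endpoints. For every $\lambda\in\R$ there are $C,c>0$, independent of the interval, such that
\begin{equation}\label{eq:ECL}
\E\Big[\sum_{j:\,\lambda_j\leq\lambda}\|1_{I_n}\varphi_j\|\,\|1_{I_m}\varphi_j\|\Big]\leq Ce^{-c|n-m|}.
\end{equation}
This is the eigenfunction correlator bound of \cite[Thm.~1.1 and end of Sect.~3]{HSS}, obtained there from fractional moments by the method of \cite[Sect.~2]{AENSS}.

\subsection{Decay of correlations and absence of BEC}

\begin{theorem}\label{thm:decay}
There are thresholds $g_1(\mu)<\infty$ for every $\mu\in\R$, and $\mu_1(g_0)>e_0$ for every $g_0>0$, with the following property. Suppose that
\[
\text{\rm(A)}\quad g_0\geq g_1(\mu)\qquad\text{or}\qquad\text{\rm(B)}\quad e_0<\mu<\mu_1(g_0).
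\]
Then there are $A,\kappa,\beta_0\in(0,\infty)$ such that for all $g\in[g_0,\infty]$, $\beta\in[\beta_0,\infty]$, $L\geq4$ and $1\leq n,m\leq L$,
\begin{equation}\label{eq:decay}
\E\Big[\esssup_{x\in I_n,\,y\in I_m}\gamma(x,y)\Big]\leq Ae^{-\kappa\dist(n,m)},
\end{equation}
where $\dist$ is the distance on the ring.
\end{theorem}

\begin{corollary}\label{cor:bec}
Under the assumptions of Theorem~\ref{thm:decay} there is $A'<\infty$ such that, for each such $g$ and $\beta$, almost surely $\limsup_{L\to\infty}\|\gamma\|/\ln L\leq A'$. In particular, there is no BEC.
\end{corollary}

Both statements are proved in Section~\ref{sec:decay}. For comparison, \cite{SW} treats $g=\infty$, bounds moments of order $\sigma<1$ of a local Hilbert-Schmidt norm of $\gamma$, and obtains $\|\gamma\|=o(L^r)$ for $r>0$.

In two respects \cite{SW} is more general. It covers excited eigenstates with any particle number, about which we make no claim at finite $g$. It also allows a larger class of potentials, whereas we use that a common shift of all $\omega_j$ is a shift of $\mu$. Some restriction on $(g,\mu)$ should be necessary, since a superfluid phase is predicted at weak coupling and weak disorder \cite{GS}. Our thresholds depend on the disorder and are not explicit, and we do not locate the transition.

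\subsection{Absence of superfluidity}

\begin{theorem}\label{thm:sf}
Assume {\rm(A)} or {\rm(B)}. There are $A,\kappa\in(0,\infty)$ such that for all $g\in[g_0,\infty]$ and $L\geq4$,
\begin{equation}
\PP\Big(\sup_\theta\big[E_L(N_\mu,\theta)-E_L(N_\mu,0)\big]>e^{-\kappa L}\Big)\leq Ae^{-\kappa L}.
\end{equation}
Consequently $\rho_s=0$ almost surely.
\end{theorem}

The proof is given in Section~\ref{sec:sf}.

\section{Proof of decay of correlations}\label{sec:decay}

We work on the lattice $\ep\Z$, $\ep=2^{-q}$, with finite $g$ and finite $\beta\geq2$, and take limits at the end. Constants $C,c$ depend only on the law of $V_\omega$, an upper bound $\bar\mu$ for $\mu$, and a lower bound $g_*>0$ for $g$. We assume $\ep$ to be small in terms of these.

A \emph{domain} $\Lambda$ is either the ring or an open interval with integer endpoints. We identify it with its lattice points and denote its length by $|\Lambda|$. Spatial integrals stand for $\ep\sum_x$, and $\nabla$ and $\Delta$ are the lattice gradient and Laplacian. Set $\psi_x=\ep^{-1/2}a_x$ for $x\in\Lambda$ and $\psi_x=0$ otherwise. With $V^\ep(x)$ the mean of $V_\omega$ over $(x-\ep,x]$, let
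\begin{equation}
H_\Lambda=\int\psi^*h\psi+\frac g2\int\psi^*\psi^*\psi\psi,\qquad h=-\Delta+V^\ep-\mu,\qquad Z_\Lambda=\tr e^{-\beta H_\Lambda}.
\end{equation}
For $0<t<\beta$ define
\begin{equation}
G_\Lambda(x,y;t)=Z_\Lambda^{-1}\tr\big(e^{-(\beta-t)H_\Lambda}\psi_xe^{-tH_\Lambda}\psi_y^*\big),\qquad\Gamma_\Lambda(x,y)=\int_0^\beta G_\Lambda(x,y;t)\,dt,
\end{equation}
and extend $G_\Lambda$ periodically in $t$. As a matrix in $x,y$, it is symmetric and positive semidefinite. Its entries are non-negative, because $e^{-tH_\Lambda}$, $\psi$ and $\psi^*$ have non-negative entries in the occupation number basis. Moreover,
\[
G_\Lambda(x,y;\beta-)=\gamma(x,y),\qquad G_\Lambda(x,y;0+)=\gamma(x,y)+\ep^{-1}1_{x=y}.
\]

\subsection{A Simon-Lieb inequality}

\begin{proposition}\label{prop:SL}
Let $B=(a,b)\subset\Lambda$ be domains, $x\in B$ and $y\in\Lambda\setminus B$. Then
\begin{equation}\label{eq:SL}
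G_\Lambda(y,x;t)\leq\frac1\ep\int_0^\beta\Big[G_\Lambda(y,a;t-s)\,G_B(a+\ep,x;s)+G_\Lambda(y,b;t-s)\,G_B(b-\ep,x;s)\Big]ds.
\end{equation}
\end{proposition}

\begin{proof}
Consider bosons of two colors. Color $1$ lives on $\Lambda$ with Hamiltonian $H_\Lambda$, and color $2$ lives on $B$ with Hamiltonian $H_B$; we set $a_{v2}=0$ for $v\notin B$. Let $J=\ep^{-2}$, $U=g/\ep$, $n_v=n_{v1}+n_{v2}$, and let $\bar\sigma$ be the color opposite to $\sigma$. Since $\sum_\sigma n_{v\sigma}(n_{v\sigma}-1)=n_v(n_v-1)-2n_{v1}n_{v2}$,
\begin{equation}\label{eq:two}
H_\Lambda+H_B=D-J\sum_{v\sim v'}\sum_\sigma a^*_{v\sigma}a_{v'\sigma}-\frac U4\sum_v\sum_{\sigma,\tau}a^*_{v\sigma}a^*_{v\bar\sigma}a_{v\tau}a_{v\bar\tau}.
\end{equation}
Here the first sum runs over ordered pairs of neighbors, and
\[
D=\sum_v\Big[(2J+V^\ep(v)-\mu)n_v+\frac U2n_v(n_v-1)\Big]
\]
depends only on the total occupation numbers. We call the terms of the two sums in \eqref{eq:two} \emph{hops} and \emph{bars}.

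Expand traces of $e^{-\beta(H_\Lambda+H_B)}$, possibly with operators inserted at given times, in a Dyson series around $D$. The states of $n$ particles at a site are the symmetric tensors of rank $n$ over the colors allowed there. On them, $a^*_\sigma\xi=\sqrt{n+1}\,P_{n+1}(\xi\otimes e_\sigma)$, where $P_n=\frac1{n!}\sum_\pi\pi$ is the symmetrizer, and $a_\sigma$ is the adjoint. Write every $P_n$ as a sum over permutations and evaluate the trace in the product basis.

The result is a sum and integral over \emph{diagrams} and their \emph{colorings}. A diagram specifies the initial numbers $n_v$, the times and positions of all operators, and the permutations, but no colors. It determines \emph{wires}, which run upward in $\{v\}\times\R/\beta\Z$ from a creation to an annihilation operator, or else close up. A coloring gives each wire a color, subject to these rules:
\begin{itemize}
\item wires outside $B$ have color $1$;
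\item the two wires at a hop have the same color;
\item at a bar, the two wires that end have opposite colors, and so do the two that begin;
\item wires attached to an inserted operator have the color of that operator.
\end{itemize}
The weight is a product of factors $J$, $U/4$, $\sqrt n$, $1/n!$ and $e^{-\int D\,dt}$. It is non-negative and \emph{does not depend on the coloring}. The series converges in each particle number sector, and positivity justifies all rearrangements.

Now join the two wires at each hop. At each bar, join the two ending wires to each other, and likewise the two beginning wires. Orient color $1$ upward and color $2$ downward. The second and third rules say precisely that the resulting curves are consistently oriented.

The quantity $\ep Z_\Lambda Z_BG_\Lambda(y,x;t)$ has the insertions $a^*_{x1}$ at time $0$ and $a_{y1}$ at time $t$. Each of its diagrams has one open curve, oriented from $x$ to $y$. Follow it until it first leaves $B$. This happens at some time $s$ through a hop $a^*_{v1}a_{v'1}$, of color $1$ because $v\notin B$, with $(v,v')=(a,a+\ep)$ or $(b,b-\ep)$. Interchange the two colors on the part of the curve before this hop. That part lies in $B$, so we obtain a valid coloring, of the same weight, for the insertions
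\[
a^*_{x2}\ \text{ at time }0,\qquad Ja^*_{v1}a_{v'2}\ \text{ at time }s,\qquad a_{y1}\ \text{ at time }t.
\]
The map is injective, since interchanging the colors on the curve that starts at $x$ undoes it. The trace with the new insertions factorizes over the two colors and equals $J\ep^2Z_\Lambda Z_B\,G_\Lambda(y,v;t-s)\,G_B(v',x;s)$. Summing over $(v,v')$ and integrating over $s$ gives \eqref{eq:SL}.
\end{proof}

For $Y\subset\Lambda\setminus B$ and $x\in B$, the proposition implies
\begin{equation}\label{eq:sub}
u(x)\leq\phi_B(x)\max\{u(a),u(b)\},\qquad u(x):=\max_{y\in Y}\sup_tG_\Lambda(y,x;t),
\end{equation}
where
\[
\phi_B(x):=\ep^{-1}\big[\Gamma_B(a+\ep,x)+\Gamma_B(b-\ep,x)\big].
\]
The factor $\phi_B$ depends only on the disorder in $B$.

\subsection{A priori bounds}

Let $E_\Lambda(N)$ be the lowest $N$-particle eigenvalue of $H_\Lambda$. The \emph{charge gap} $\delta_\Lambda$ is the difference between the two smallest terms of the sequence $(E_\Lambda(N))_{N\geq0}$, or $1$ if that difference exceeds $1$. We write $\cN$ for the particle number and $T=\int\psi^*(-\Delta)\psi$.

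\begin{lemma}\label{lem:apriori}
For every domain and every $\omega$:
\begin{enumerate}
\item[\rm(i)] $H_\Lambda\geq\frac12T+\cN-C|\Lambda|$, and hence $\tr e^{-H_\Lambda}\leq e^{C|\Lambda|}$.
\item[\rm(ii)] $\gamma(x,y)\leq C$ and $G_\Lambda(x,y;t)\leq C(1+t^{-1/2})$ for $0<t<\beta$. If $\dist(x,y)\geq1$, then $G_\Lambda(x,y;t)\leq C$.
\item[\rm(iii)] $G_\Lambda(x,y;t)\leq e^{C|\Lambda|-\delta_\Lambda\min\{t,\beta-t\}}$ for $1\leq t\leq\beta-1$.
\end{enumerate}
In particular, $\Gamma_\Lambda\leq C\min\{\beta,|\Lambda|/\delta_\Lambda\}$.
\end{lemma}

\begin{proof}
(i) On an interval $I$ of length $l$ we have
\begin{equation}\label{eq:sob}
|f(x)|^2\leq2|f(y)|^2+2l\int_I|\nabla f|^2\qquad(x,y\in I).
\end{equation}
Apply this in the coordinate $x$ of one particle, with $y$ the position of another particle in $I$ if there is one. Integrating over $x$ and summing over the particles gives, for the number $\cN_I$ of particles in $I$,
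\[
\cN_I\leq1+2l\int_I\psi^*\psi^*\psi\psi+2l^2\int_I(\nabla\psi)^*\nabla\psi.
\]
Let $\cE_n=\int_{I_n}[(\nabla\psi)^*\nabla\psi+\frac g2\psi^*\psi^*\psi\psi]$. Dividing $I_n$ into intervals of dyadic length $l$ yields
\begin{equation}\label{eq:number}
\cN_{I_n}\leq l^{-1}+Cl\,\cE_n.
\end{equation}
Summing over $n$ with $l$ small proves the operator bound. The trace bound follows by comparison with the ideal gas.

(ii) Let $\rho(x)=\gamma(x,x)$ and $\bar\rho=\max\rho$, so that $\gamma\leq\bar\rho$. We have $[H_\Lambda,\psi_x]=-(h\psi)_x-g\psi_x^*\psi_x\psi_x$, and the last operator product has non-negative entries. Hence, in the variable $x$,
\begin{equation}\label{eq:heat}
\partial_tG_\Lambda\leq(\Delta+C)G_\Lambda\qquad(0<t<\beta).
\end{equation}
For $t\leq1$ this gives $G_\Lambda(x,y;t)\leq C(p_t(x,y)+\bar\rho)$, where $p_t$ is the lattice heat kernel. For such $t$, uniformly in $\ep$, $p_t\leq Ct^{-1/2}$, and $p_t\leq C$ at distances at least $1$. The function $f(t)=G_\Lambda(x,x;t)$ is convex, so $f(t)\leq\max\{f(1),\rho(x)\}\leq C(1+\bar\rho)$ on $[1,\beta)$. By positive semidefiniteness the same bound holds off the diagonal. It remains to show $\bar\rho\leq C$.

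Convexity and $\beta\geq2$ give $\langle\psi_x^*[H_\Lambda,\psi_x]\rangle=f'(\beta-)\geq-f(1)$. Therefore
\[
\langle\psi_x^*(-\Delta\psi)_x\rangle+g\langle\psi_x^*\psi_x^*\psi_x\psi_x\rangle\leq C(1+\bar\rho).
\]
The first term equals the mean of $\langle(\nabla\psi)^*\nabla\psi\rangle$ over the two bonds at $x$, minus $\frac12\Delta\rho(x)$. Integrating against a smooth cutoff gives $\langle\cE_n\rangle\leq C(1+\bar\rho)$.

Finally, $|\nabla\sqrt\rho|^2\leq\langle(\nabla\psi)^*\nabla\psi\rangle$ by the triangle inequality. Apply \eqref{eq:sob} to $\sqrt\rho$ on a subinterval of $I_n$ of length $\sqrt l$, average over $y$, and use \eqref{eq:number}. For $x\in I_n$ this gives
\[
\rho(x)\leq2l^{-1/2}\langle\cN_{I_n}\rangle+2l^{1/2}\langle\cE_n\rangle\leq2l^{-3/2}+Cl^{1/2}(1+\bar\rho).
\]
Taking $l$ to be a small power of $1/4$ proves $\bar\rho\leq C$.

(iii) It suffices to take $x=y$. Let $K_i$ be the eigenvalues of $H_\Lambda$ minus the lowest one. Then
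\[
G_\Lambda(x,x;t)\leq\sum_{i,j}|\langle j|\psi_x^*|i\rangle|^2e^{-(\beta-t)K_i-tK_j}.
\]
In a non-zero term the two states have different particle numbers, so $\max\{K_i,K_j\}\geq\delta_\Lambda$. The sum is thus at most $e^{-\delta_\Lambda(\min\{t,\beta-t\}-1)}$ times its value at $\beta=2$, $t=1$. That value is at most $e^{C|\Lambda|}$ by (i), (ii) and $E_\Lambda(0)=0$.

For the last claim use (ii) where $\min\{t,\beta-t\}\leq C|\Lambda|/\delta_\Lambda$, and (iii) elsewhere.
\end{proof}

Integrating \eqref{eq:heat} over $t$ shows that $-\Delta\Gamma_B(\cdot,x)\leq C\Gamma_B(\cdot,x)+\ep^{-1}1_{\{x\}}$ on $B=(a,b)$. Let $J_-=[a,a+1]$ and $J_+=[b-1,b]$. Testing against $\zeta(v)=(a+1-v)_+^2$ and summing by parts gives
\begin{equation}\label{eq:flux}
\ep^{-1}\Gamma_B(a+\ep,x)\leq\zeta(x)+C\int_{J_-}\Gamma_B(v,x)\,dv,
\end{equation}
and similarly at $b$. Consequently
\begin{equation}\label{eq:crude}
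\phi_B(x)\leq C\beta\qquad\text{and}\qquad\phi_B(x)\leq C_1|B|/\delta_B\qquad(x\in B).
\end{equation}
If $f\geq0$ and $-\Delta f\leq Cf$ on $[-1,1]$, then $2f(0)\leq f(r)+f(-r)+C\int_{-1}^1f$ for $0\leq r\leq1$, and so $f(0)\leq C\int_{-1}^1f$. Together with \eqref{eq:flux} this yields, for $B=(-\ell,\ell)$ and $\ell\geq3$,
\begin{equation}\label{eq:smear}
\phi_B(0)\leq C\int_{-1}^1\int_{J_-\cup J_+}\Gamma_B(v,x)\,dv\,dx.
\end{equation}

We also need a Wegner estimate \cite{Weg} for the charge gap. It is obtained by averaging along the constant direction, a device familiar from multi-particle localization (cf.~\cite{CS}).

\begin{lemma}\label{lem:wegner}
The gap $\delta_\Lambda$ is Lipschitz continuous in $\omega$, in the maximum norm, with constant $C|\Lambda|$. If the $\omega_j\in[0,w]$ are independent and have densities of total variation at most $v$ on $\R$, then $\PP(\delta_\Lambda\leq s)\leq Cv|\Lambda|^2s$ for all $s>0$.
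\end{lemma}

\begin{proof}
By Lemma~\ref{lem:apriori}(i) and $E_\Lambda(0)=0$, only $N\leq C|\Lambda|$ matter for $\delta_\Lambda$, even if $\mu$ is changed by at most $1$. Each $E_\Lambda(N)$ has Lipschitz constant $N$, which proves the first claim.

For the second we may take $s<1$. Adding $t$ to all $\omega_j$ adds $tN$ to $E_\Lambda(N)$. The concave, piecewise linear function $t\mapsto\min_N(E_\Lambda(N)+tN)$ has at most $C|\Lambda|$ kinks in the relevant range. If $t$ is farther than $s$ from all kinks, the same $N$ is the unique minimizer at $t\pm s$, and so the gap at $t$ exceeds $s$. Thus each line in the direction $(1,\dots,1)$ meets $\{\delta_\Lambda\leq s\}$ in a set of parameters $t$ of measure at most $C|\Lambda|s$. On each line the joint density is bounded by its variation along the line. The integral of this variation over all lines is at most $v|\Lambda|$. (For non-smooth densities, mollify first.)
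\end{proof}

\subsection{A finite-volume criterion}

The next proof is a multiscale analysis in the spirit of \cite{FS,DK}. To get a purely exponential bound on the expectation, we order resonances by their depth and reveal the binary digits of the $\omega_j$ in stages.

\begin{proposition}\label{prop:msa}
There is $\ell_*$, depending only on $\bar\mu$, $g_*$ and the law of $V_\omega$, with the following property. Suppose that for some integer $\ell\geq\ell_*$
\begin{equation}\label{eq:FVC}
\PP\big(\phi_{(-\ell,\ell)}(0)>\tfrac12\big)\leq\ell^{-1}.
\end{equation}
Let $z$ be an integer, and let $[z-R,z+R]\subset\Lambda$ have distance at least $1$ from $Y\subset\Lambda$. Then the function $u$ in \eqref{eq:sub} satisfies $\E[u(z)]\leq Ae^{-\kappa R}$. The constants $A,\kappa>0$ depend only on $\ell$ and the data above.
\end{proposition}

\begin{proof}
Let $n=\lfloor R/\ell\rfloor-1$, $z_j=z+j\ell$ and $u_j=u(z_j)$. By Lemma~\ref{lem:apriori}, $u_j\leq C$ for $|j|\leq n+1$, so we may assume that $n$ is large. Call $j\in\{-n,\dots,n\}$ \emph{good} if $\phi_{(z_{j-1},z_{j+1})}(z_j)\leq\frac12$, and \emph{bad} otherwise. By \eqref{eq:sub} and \eqref{eq:crude},
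\begin{align}
u_j&\leq\tfrac12\max\{u_{j-1},u_{j+1}\}&&\text{if $j$ is good},\label{eq:good}\\
u_j&\leq C_1|K|\delta_K^{-1}\max\{u_a,u_b\}&&\text{if }a<j<b,\ K=(z_a,z_b).\label{eq:any}
\end{align}
Set $r_k=2^kr_0$ and $r_0=\lceil C_2\ln\ell\rceil$, with a large constant $C_2$. Let $\cF_0$ be trivial, and for $k\geq1$ let $\cF_k$ be generated by the numbers $\lfloor2^{r_k}\omega_j/w\rfloor$. Given $\cF_k$, the $\omega_j$ are independent, with densities of total variation at most $C2^{r_k}$.

\medskip\noindent\emph{Step 1: An elimination procedure.}
Fix any set $\mathcal B\subset\{-n,\dots,n\}$. We construct sets $S_0\supset S_1\supset\cdots$, starting with the complement $S_0$ of $\mathcal B$. A \emph{link} of $S_k$ is a pair of consecutive elements. Each link is labeled regular or singular, and $F_k$ is the number of singular ones. A link $(a,b)$ of $S_0$ is regular if $b=a+1$ and singular otherwise, so $F_0\leq|\mathcal B|$.

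Let $k\geq1$ and $r=r_k$. For each singular link $(a,b)$ of $S_{k-1}$, remove the $2r$ largest elements $\leq a$ and the $2r$ smallest elements $\geq b$ (all of them if there are fewer). What remains is $S_k$. Links that survive were regular and keep this label.

A new link $(a,b)$ encloses at least one singular link of $S_{k-1}$. List the elements of $S_{k-1}$ in $[a,b]$ from the left as $a=a_0<a_1<\cdots$ and from the right as $b=b_0>b_1>\cdots$. By construction the first enclosed singular link begins at $a_{2r}$, and the last one ends at $b_{2r}$. Put $K=(z_{a_r},z_{b_r})$. We label $(a,b)$ regular if
\begin{equation}\label{eq:test}
C_1|K|\delta_K^{-1}\leq2^{r-1}
\end{equation}
holds throughout the atom of $\cF_k$ that contains $\omega$, and singular otherwise.

Thus $S_k$ and the intervals $K$ of step $k$ are $\cF_{k-1}$-measurable, and the labels are $\cF_k$-measurable. Since $r_k\to\infty$, the procedure ends with a set $S_\infty$ without singular links. The number of indices missing from $S_\infty$ is at most
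\begin{equation}\label{eq:loss}
(1+8r_0)|\mathcal B|+X_{\mathcal B},\qquad X_{\mathcal B}:=8\sum_{k\geq1}r_kF_k.
\end{equation}

\medskip\noindent\emph{Step 2: Decay along regular links.}
Let $\mathcal B$ be the set of bad indices. We claim that every regular link $(a,b)$ satisfies
\begin{equation}\label{eq:max}
u_j\leq\max\{u_a,u_b\}\qquad(a\leq j\leq b).
\end{equation}
First suppose that $c_0<\dots<c_m$ are good and that \eqref{eq:max} holds for all the pairs $(c_{i-1},c_i)$. Then \eqref{eq:good} gives $u_{c_i}\leq\frac12\max\{u_{c_{i-1}},u_{c_{i+1}}\}$ for $0<i<m$, and hence
\begin{equation}\label{eq:chain}
u_{c_i}\leq2^{-\min\{i,m-i\}}\max\{u_{c_0},u_{c_m}\}.
\end{equation}
We prove \eqref{eq:max} by induction on $k$, the case $k=0$ being trivial. For a new regular link let $M=\max_{a\leq j\leq b}u_j$. Applying \eqref{eq:chain} to $a_0,\dots,a_{2r}$ and to $b_{2r},\dots,b_0$ gives $u_{a_r},u_{b_r}\leq2^{-r}M$. By \eqref{eq:any} and \eqref{eq:test}, $u_j\leq M/2$ for $a_r<j<b_r$, and in particular at $a_{2r}$ and $b_{2r}$. By \eqref{eq:chain} and the induction hypothesis, $u_j\leq\max\{u_a,M/2\}$ on $[a,a_{2r}]$, and similarly on $[b_{2r},b]$. Hence $M\leq\max\{u_a,u_b,M/2\}$, which proves \eqref{eq:max}.

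If \eqref{eq:loss} is at most $n/2$, then $S_\infty$ has at least $n/2$ elements on each side of $0$. In that case \eqref{eq:max} and \eqref{eq:chain} give $u_0\leq C2^{-n/2}$.

\medskip\noindent\emph{Step 3: Few indices are removed.}
Let $\mathcal B$ again be a fixed set. If a new link is labeled singular in step $k$, then $\delta_K(\omega)\leq C|K|2^{-r_k}$ by Lipschitz continuity. By Lemma~\ref{lem:wegner} the conditional probability of this event, given $\cF_{k-1}$, is at most
\[
\min\{1,C|K|^32^{r_{k-1}-r_k}\}\leq C|K|2^{-r_k/6}.
\]
The intervals $K$ of step $k$ are disjoint and have total length at most $2n\ell$. Their labels are therefore conditionally independent, and
\[
\E\big[2^{r_kF_k/12}\,\big|\,\cF_{k-1}\big]\leq\exp\big(Cn\ell\,2^{-r_k/12}\big).
\]
Iterating, we find $\E[2^{X_{\mathcal B}/96}]\leq2^{n/1000}$ if $C_2$ is large. Hence $\PP(X_{\mathcal B}>n/4)\leq2^{n/1000-n/384}$.

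Let $\eta=(4+32r_0)^{-1}$. For large $\ell$ there are at most $(3e/\eta)^{\eta n}\leq2^{n/1000}$ sets with $|\mathcal B|\leq\eta n$. So, except with probability $e^{-cn}$, the quantity \eqref{eq:loss} is at most $n/2$ for all of these sets simultaneously.

Finally, indices of equal parity are bad independently. By \eqref{eq:FVC}, $p$ given indices are all bad with probability at most $\ell^{-p/2}$. With $p=\lceil\eta n\rceil$, the probability of at least $p$ bad indices is at most $(3e\eta^{-1}\ell^{-1/2})^p\leq e^{-\eta n}$ for large $\ell$. Together with Step~2 and $u_0\leq C$, this proves the proposition.
\end{proof}

\subsection{Verification of the criterion}

In this subsection $B=(-\ell,\ell)$. Suppose that the continuum Hamiltonian on $B$, with Dirichlet conditions, has a non-degenerate ground state $\Omega$. Let $\mathcal K$ be this Hamiltonian minus its ground state energy. For real $f,f'\in L^2(B)$ set
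\begin{equation}\label{eq:Gcont}
\Gamma^g(f,f')=\langle a^*(f)\Omega,\mathcal K^{-1}a^*(f')\Omega\rangle+\langle a(f)\Omega,\mathcal K^{-1}a(f')\Omega\rangle.
\end{equation}
By Lemma~\ref{lem:limit} in the appendix, this is the limit of $\iint f\,\Gamma_Bf'$ as $\ep\to0$ and $\beta\to\infty$. That lemma also carries the bound on $\gamma$, the bound $N\leq C\ell$ on the ground state particle number, and Lemma~\ref{lem:wegner} over to the continuum.

\begin{lemma}\label{lem:TG}
Let $g=\infty$, $f=1_{[-1,1]}$, and $f'=1_{J_+}$ or $1_{J_-}$. For every $\tau>0$, all sufficiently large $\ell\in4\Z$ and all $\mu\leq\bar\mu$, the following holds with probability at least $1-(4\ell)^{-1}$: the ground state is non-degenerate and $|\Gamma^\infty(f,f')|\leq\tau$.
\end{lemma}

\begin{proof}
We treat $J_+$; the other case is its mirror image. Girardeau's map \cite{Gir} turns the system into free fermions, with $a^*(x)=c^*(x)(-1)^{\cN_{<x}}$, where $\cN_{<x}$ counts the particles to the left of $x$. If $\delta_B>0$, the ground state $\Omega$ is the Fermi sea, and $\mathcal K\geq\delta_B$ in the sectors with one particle more or less.

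Let $\Phi=a^*(f)\Omega$ and $\Phi'=a^*(f')\Omega$. Their norms are bounded by $C$, because $\gamma\leq C$. The part of $\langle\Phi,\mathcal K^{-1}\Phi'\rangle$ with $\mathcal K>M$ is therefore at most $C/M$. We fix $M$ so that this is at most $\tau/4$. It remains to bound $\langle\Phi,\mathcal T\Phi'\rangle$, where $\mathcal T=\mathcal K^{-1}1(0<\mathcal K\leq M)$.

For this we construct an almost conserved charge, combining the left/right decomposition of \cite{SW} with the idea of a dressed charge operator (cf.~\cite{BBDF}). Let $P$ project onto the one-particle eigenfunctions with $\lambda_j\leq\bar\mu+M$. Let $\Theta$ be the indicator function of $(-\ell,\ell/2]$, and put
\[
R_0=\sum_{j:\,\lambda_j\leq\bar\mu+M}\|\Theta\varphi_j\|^2\,|\varphi_j\rangle\langle\varphi_j|,\qquad R=R_0+(1-P)\Theta(1-P).
\]
Denote by $Q$ the fermionic second quantization of $R$. It leaves the Fock space over $\operatorname{ran}P$ invariant and commutes with $\mathcal K$ there. This space contains $\Omega$ and the range of $\mathcal T$. Hence $[Q,\mathcal T]=0$, and $Q\Omega=q\Omega$ for some $q\in\R$.

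Let $\chi_l,\chi,\chi_r$ be the indicator functions of the three parts into which $\ell/4$ and $3\ell/4$ divide $B$. We have $\chi_r(R-\Theta)=\chi_rR_0-\chi_rP\Theta(1-P)$. There is a corresponding identity for $\chi_l$, with $R$, $R_0$, $\Theta$ replaced by $1-R$, $P-R_0$, $1-\Theta$. It follows that $R'=\Theta+\chi(R-\Theta)\chi$ satisfies
\[
\|R-R'\|\leq\xi:=4\sum_{j:\,\lambda_j\leq\bar\mu+M}\Big(\|\chi_r\varphi_j\|\,\|\Theta\varphi_j\|+\|\chi_l\varphi_j\|\,\|(1-\Theta)\varphi_j\|\Big).
\]
By \eqref{eq:ECL}, $\E[\xi]\leq C'e^{-c'\ell}$, with constants depending on $M$.

The second quantization $Q'$ of $R'$ commutes with $\cN_{<x}$ for $x$ outside the middle part. Hence $[Q',a^*(f)]=a^*(f)$ and $[Q',a^*(f')]=0$. On $N$ particles, $\|Q-Q'\|\leq N\xi$ and $\|a^*(f)\|\leq C\sqrt{N+1}$. Since $N\leq C\ell$, we obtain
\[
\|(Q-q-1)\Phi\|+\|(Q-q)\Phi'\|\leq C\ell^{3/2}\xi.
\]
Therefore
\[
|\langle\Phi,\mathcal T\Phi'\rangle|=\big|\langle\Phi,\mathcal T(Q-q)\Phi'\rangle-\langle(Q-q-1)\Phi,\mathcal T\Phi'\rangle\big|\leq C\ell^{3/2}\xi/\delta_B.
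\]
By Lemma~\ref{lem:wegner} and Markov's inequality, $\delta_B\geq\ell^{-4}$ and $\xi\leq\ell^{-6}$ except with probability $O(\ell^{-2})$. The last bound is then at most $\tau/4$ for large $\ell$. The second term in \eqref{eq:Gcont} is handled in the same way, with $q-1$ in place of $q+1$.
\end{proof}

\begin{lemma}\label{lem:FVC}
The thresholds $g_1$ and $\mu_1$ can be chosen so that, under {\rm(A)} or {\rm(B)}, there are $\ell\geq\ell_*$, $\beta_0$ and $\ep_0$ for which \eqref{eq:FVC} holds for all finite $g\geq g_0$, all finite $\beta\geq\beta_0$ and all $\ep\leq\ep_0$.
\end{lemma}

\begin{proof}
For (A) take $g_*=1$ and $\bar\mu=\mu$. For (B) take $g_*=g_0$ and $\bar\mu=e_0+1$. Choose $\tau$ with $2C\tau<\frac12$, where $C$ is the constant in \eqref{eq:smear}, and then choose $\ell\geq\ell_*$ as in Lemma~\ref{lem:TG}.

(A) If no choice of $g_1,\beta_0,\ep_0$ worked, \eqref{eq:FVC} would fail along a sequence with $\ep_k\to0$ and $g_k,\beta_k\to\infty$. By \eqref{eq:smear} and Lemmas~\ref{lem:TG} and~\ref{lem:limit}, $\limsup_k\phi_B(0)<\frac12$ except with probability $(2\ell)^{-1}$. By Fatou's lemma \eqref{eq:FVC} then holds for large $k$, a contradiction.

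(B) Let $\mu_1$ be the minimum of $\bar\mu$ and the lowest Dirichlet eigenvalue of $-d^2/dx^2+V_0$ on $B$. Then $\mu_1>e_0$. For $\mu<\mu_1$ the vacuum is the unique ground state on $B$, for all $g$ and $\omega$, so $\Gamma^g=\Gamma^\infty$. The argument for (A) now applies along sequences with $\ep_k\to0$, $\beta_k\to\infty$ and $g_k\to g\in[g_0,\infty]$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $\Lambda$ be the ring and $Y=I_m$. Since $\gamma\leq C$, we may assume $d=\dist(n,m)\geq3$. Proposition~\ref{prop:msa} applies at $z=n-1$ and $z=n$ with $R=d-2$. Let $\delta$ be the charge gap of $(n-1,n)$. By \eqref{eq:sub}, \eqref{eq:crude} and $u\leq C$ on $I_n$,
\[
\max_{x\in I_n,\,y\in I_m}\gamma(x,y)\leq\max_{I_n}u\leq C\delta^{-1/4}\big(u(n-1)+u(n)\big)^{1/4}.
\]
Lemma~\ref{lem:wegner} gives $\E[\delta^{-1/2}]\leq C$. H\"older's inequality thus yields \eqref{eq:decay} on the lattice, uniformly in the parameters of Lemma~\ref{lem:FVC}.

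Now let $\ep_k\to0$ and $g_k\to g\in[g_0,\infty]$ at fixed $\beta$. By Lemma~\ref{lem:limit} the kernels converge in $L^2$. The essential supremum is lower semicontinuous under this convergence, so \eqref{eq:decay} follows from Fatou's lemma. The limit $\beta\to\infty$ is taken in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bec}]
Let $s_{nm}\leq C$ denote the supremum in \eqref{eq:decay}. By Schur's test, $\|\gamma\|\leq\max_n\sum_ms_{nm}$. The terms with $\dist(n,m)\leq4\kappa^{-1}\ln L$ contribute $O(\ln L)$. The sum of $s_{nm}$ over all other pairs has expectation at most $AL^{-2}$. By the Borel-Cantelli lemma, it is almost surely less than $1$ for large $L$.
\end{proof}

\section{Proof of the absence of superfluidity}\label{sec:sf}

We show that even at an exponentially low temperature, particles are unlikely to wind around the ring. We may assume that $L$ is large. Let $\Lambda$ be the ring, with parameters as in Lemma~\ref{lem:FVC}. Let $H^\theta_\Lambda$ be obtained by multiplying the hopping amplitudes across the bond $(0,\ep)$ by $e^{\pm i\theta}$. Denote its partition function by $Z_\Lambda^\theta$ and its lowest eigenvalue by $E^\theta$.

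Take $B=(0,b)$ with $b=L-1$. The colored diagrams of $Z_\Lambda Z_B$ from the proof of Proposition~\ref{prop:SL} define a probability measure $\mathbf P$, in which all curves are closed. Let $W$ be the number of hops from $0$ to $\ep$ minus the number of hops from $\ep$ to $0$. All of these hops have color $1$, so $Z^\theta_\Lambda/Z_\Lambda$ is the $\mathbf P$-expectation of $e^{i\theta W}$. Hence
\[
1-Z^\theta_\Lambda/Z_\Lambda\leq2\,\mathbf P(W\neq0).
\]
If $W\neq0$, some oriented curve enters $B$ at one end and next leaves it at the other. Interchange the colors on such an arc. For an arc from left to right, the two hops at its ends become the insertions $Ja^*_{\ep,2}a_{0,1}$ and $Ja^*_{b,1}a_{b-\ep,2}$. As before, this preserves the weight and is injective on colored diagrams with a marked arc. Integrating over the two times and counting both directions, we get
\begin{equation}\label{eq:wind}
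\mathbf P(W\neq0)\leq2\beta\ep^{-2}\int_0^\beta G_B(b-\ep,\ep;t)\,G_\Lambda(0,b;-t)\,dt\leq C\beta\int_{J_-}\int_{J_+}\Gamma_B(y,x)\,dy\,dx.
\end{equation}
The second inequality uses Lemma~\ref{lem:apriori}(ii) with $\dist(0,b)=1$, and \eqref{eq:flux} at both ends of $B$.

Let $z=\lfloor L/2\rfloor$. Apply \eqref{eq:sub} in the domain $B$, with the subinterval $(0,z)$ and $Y=J_+\cap B$. By \eqref{eq:crude}, the integrand on the right of \eqref{eq:wind} is at most $C\beta^2u(z)$. Proposition~\ref{prop:msa} with $R=\lfloor L/4\rfloor$ now gives
\[
\E\Big[\sup_\theta\big(1-Z^\theta_\Lambda/Z_\Lambda\big)\Big]\leq A_1\beta^3e^{-\kappa_1L},
\]
with $A_1,\kappa_1>0$ independent of $L$, $\beta$, $g$ and $\ep$.

Choose $\beta=e^{\kappa_1L/6}$. Except with probability $2A_1e^{-\kappa_1L/2}$, we then have $Z_\Lambda^\theta\geq Z_\Lambda/2$ for all $\theta$. The expansion also shows that $\tr e^{-H^\theta_\Lambda}\leq\tr e^{-H_\Lambda}\leq e^{CL}$. On this event, therefore,
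\[
\tfrac12e^{-\beta E^0}\leq Z_\Lambda^\theta\leq e^{-(\beta-1)E^\theta+CL}.
\]
Since $E^0\leq0$, it follows that $E^\theta-E^0\leq s:=CL/\beta$ for all $\theta$.

By Lemma~\ref{lem:wegner}, $\delta_\Lambda\geq2s$ except with probability $CL^3/\beta$. The twist cannot lower the energy in any particle number sector, by the diamagnetic inequality. When both bounds hold, $E^\theta$ is thus attained in the same sector as $E^0$.

Finally, let $\ep_k\to0$ and $g_k\to g$. By Fatou's lemma, both bounds hold for infinitely many $k$, except with probability exponentially small in $L$. Lemma~\ref{lem:limit} then gives $E_L(N_\mu,\theta)-E_L(N_\mu,0)\leq s$ for all $\theta$. This proves the estimate in Theorem~\ref{thm:sf}, and $\rho_s=0$ follows from the Borel-Cantelli lemma. \hfill\qed

\appendix
\section{Appendix: The continuum limit}

We identify lattice functions with step functions, the site $x$ corresponding to $(x-\ep,x]$.

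\begin{lemma}\label{lem:limit}
Fix $\omega$ and a domain $\Lambda$. Let $\ep_k\to0$, and let $g_k\geq g_*$ be finite with $g_k\to g\leq\infty$.
\begin{enumerate}
\item[\rm(i)] The lowest eigenvalue in each particle number sector, with any twist, converges to its continuum value. So does $\delta_\Lambda$.
\item[\rm(ii)] For fixed $\beta\in[2,\infty)$, the kernel $\gamma$ converges in $L^2$.
\item[\rm(iii)] If $\Lambda$ is an interval, the continuum ground state is non-degenerate and $\beta_k\to\infty$, then $\iint f\,\Gamma_\Lambda f'\to\Gamma^g(f,f')$ for indicator functions $f,f'$ of intervals.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $N$ and the twist, and let $\Phi_k$ be normalized lattice functions of bounded energy. By convexity, the kinetic energy of the multilinear interpolant $\tilde\Phi_k$ is at most that of $\Phi_k$. On each lattice cube, $\tilde\Phi_k$ differs from its corner values by at most the sum of the differences along the edges. Hence $\|\tilde\Phi_k-\Phi_k\|=O(\ep_k)$. For the same reason, the trace of $\tilde\Phi_k$ on a hyperplane $\{x_i=x_j\}$ differs from the lattice values there by $O(\ep_k^{1/2})$ in $L^2$.

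The embedding of $H^1$ into $L^2$ and the trace maps are compact, and $V^\ep\to V_\omega$ boundedly almost everywhere. So a subsequence of $\Phi_k$ converges in $L^2$, to a function whose energy is at most the lower limit of the energies. If $g=\infty$, this function vanishes on the hyperplanes.

Conversely, smooth symmetric functions satisfying the boundary conditions form a core for the continuum form. For $g=\infty$ we take them to vanish near the hyperplanes. Their restrictions to the lattice converge in norm and in energy.

By the min-max principle, all eigenvalues in the sector converge, and the spectral projections onto the limiting eigenspaces converge in norm. Lemma~\ref{lem:apriori}(i) controls high energies and large particle numbers uniformly in $k$. Therefore $(\cN+1)e^{-tH_\Lambda}$ converges in trace norm for every $t>0$. This proves (i) and (ii).

Under the assumptions of (iii), the Gibbs states converge in the same sense to the projection onto $\Omega$. For fixed $t>0$ it follows that
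\begin{align*}
\iint f(x)\,G_\Lambda(x,y;t)\,f'(y)&\to\langle a^*(f)\Omega,e^{-t\mathcal K}a^*(f')\Omega\rangle,\\
\iint f(x)\,G_\Lambda(x,y;\beta_k-t)\,f'(y)&\to\langle a(f)\Omega,e^{-t\mathcal K}a(f')\Omega\rangle.
\end{align*}
Integrate both over $0<t<\beta_k/2$. Since $\delta_\Lambda$ has a positive limit, Lemma~\ref{lem:apriori}(ii) and (iii) justify dominated convergence.
\end{proof}

\end{document}
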